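\documentclass[12pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb,hyperref}
\newtheorem{maintheorem}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{corollary*}{Corollary}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\fn}{\mathfrak n}
\newcommand{\pt}{\partial}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\df}{def}

\begin{document}

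\title[K\"ahler--Einstein metrics on parabolic moduli]{K\"ahler--Einstein metrics on moduli spaces of parabolic bundles of arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{parabolic bundles, flat unitary bundles, K-stability, K\"ahler--Einstein metrics, Hecke operators, Frobenius trace}
\subjclass[2020]{14D20, 14H60, 32Q20, 14G17}

\begin{abstract}
Flat $SU(r)$-bundles on a punctured Riemann surface, whose holonomy at each puncture has equally spaced eigenvalues, are parameterized by a Fano variety. Leaving aside a few cases of dimension at most three, we prove that this variety is K-semistable for every rank and every pointed curve. It carries a K\"ahler--Einstein metric whenever the punctured surface has Euler characteristic at most $-2$. The proof uses Hecke operators in characteristic $p$ to show that the Frobenius trace pairing on half-anticanonical sections is asymptotically perfect.
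\end{abstract}

\maketitle

\section{Introduction}

Moduli spaces of flat unitary bundles tend to be positively curved. The curvature of their Weil--Petersson metric is that of a higher direct image \cite{ST92}, and Choi and Schumacher deduced from their general formula that its holomorphic sectional curvature is semi-positive \cite{CS24}. Over a curve, with the determinant fixed, these spaces are often Fano varieties. The Ricci form of the Weil--Petersson metric then involves the determinant of a Laplacian, see \cite{TZ08}. One is led to ask whether the first Chern class contains a K\"ahler--Einstein metric, or equivalently whether the moduli space is K-polystable.

For rank two and odd degree on a closed surface, K-stability is a conjecture recorded in \cite{Zha24}. In genus two the moduli space is an intersection of two quadrics, for which see \cite{SS17}. Keller proved K-stability for a general curve of any genus (we refer to the account in \cite{WW26}), and Zhao treated Thaddeus' spaces of pairs in genus two \cite{Zha24}. In arbitrary rank, Wang and Wen proved the slope stability of the tangent sheaf \cite{WW26}.

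Here we treat arbitrary rank and arbitrary curves, in the presence of at least one marked point. We consider complete flags with the weights for which the natural polarization is anticanonical, cf.\ \cite{MY20}. Neither the curve nor the marked points are assumed to be general. The marked point is used in an essential way, and we make no claim about closed surfaces.

The method is reduction modulo $p$. Frobenius splittings of such moduli spaces were constructed by Mehta--Ramadas \cite{MR96} and Sun--Zhou \cite{SZ20}. We need much more, namely that the trace pairing on sections of $K^{(1-p)/2}$ is almost perfect. This pairing was studied by Pande \cite{Pan23} in connection with a Frobenius version of Tian's $\alpha$-invariant. Its perfectness for complete flag manifolds is a classical property of the Steinberg module.

We control the pairing by Hecke operators, which are characteristic $p$ analogues of the operators on half-densities in \cite{BK21,EFK23}. As in \cite{EFK23}, their eigenvalues satisfy oper equations. They also satisfy Cartier equations, which are related to the Bethe equations of \cite{MV04} and, in rank two, to Mochizuki's nilpotent indigenous bundles \cite{Moc96}. Averaging over subsheaves, in the manner of Drinfeld and Laumon \cite{Lau87}, shows that the pairing can only degenerate when an eigenvalue has a zero of order at least $p$. We remove such zeros by twisting with the fibers of the universal bundle at a bounded number of general points. This twist has no effect on volumes.

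\tableofcontents

\section{Notation and statement of the results}

Let $C$ be a smooth complex projective curve of genus $g$, with canonical bundle $K$, and let $D=x_1+\dots+x_m$ be a reduced divisor with $m\ge1$. Fix $r\ge2$ and set
\[
q=2g-2+m,\qquad n=\tbinom r2q+(r-1)(g-1).
\]
We always assume that $(r-1)q\ge3$. For $q>0$ this excludes only cases with $n\le3$.

A \emph{parabolic bundle} is a vector bundle of rank $r$ with a complete flag at each $x_i$. Stability refers to the weights $0,1/r,\dots,(r-1)/r$. Let $\cM$ be the stack of parabolic bundles with trivialized determinant, $M$ the moduli space of semistable ones, and $M^s$ the stable locus. Then $\dim M=n$. Any other determinant gives an isomorphic space, by elementary transformations and twisting. By \cite{MS80}, $M$ is the space of conjugacy classes of representations $\pi_1(C\setminus D)\to SU(r)$ for which the eigenvalues at each puncture form a regular $r$-gon. It is a Fano variety (Section~\ref{SS:moduli}).

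\begin{maintheorem}\label{T:KE}
For every $(C,D)$ and $r$ as above, $M$ is K-semistable. If $q\ge2$, then $M$ is K-polystable and carries a K\"ahler--Einstein metric.
\end{maintheorem}

If $M$ is singular, the metric is understood in the usual sense: it is smooth on the regular locus and has bounded local potentials. For $r=2$ and odd $m$ the space $M$ is smooth. Casagrande's description of the case $g=0$ in \cite{Cas15} gives the following.

\begin{corollary*}
For $k\ge2$, the manifold of $(k-2)$-planes in any smooth intersection of two quadrics in $\PP^{2k}$ carries a K\"ahler--Einstein metric.
\end{corollary*}

For a prime divisor $F$ over $M$, let $A=A_M(F)$ be its log discrepancy and put $v(\tau)=\vol(-K_M-\tau F)$. By \cite{Fuj19,Li17}, K-semistability is equivalent to the inequality
\begin{equation}\label{E:beta}
\int_0^\infty v(\tau)\,d\tau\le A\,v(0)
\end{equation}
for all $F$. We prove a pointwise statement, from which \eqref{E:beta} follows by integration.

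\begin{maintheorem}\label{T:vol}
For every prime divisor $F$ over $M$,
\[
v(\tau)+v(2A-\tau)\le v(0)\qquad\text{for }0\le\tau\le2A .
\]
In particular $v(\tau)=0$ for $\tau\ge 2A$.
\end{maintheorem}

The source of this symmetry is the next result. The trace $\tr$ is recalled in Section~\ref{SS:trace}.

\begin{maintheorem}\label{T:pairing}
There is an integer $b\ge0$ such that, on the reductions of $M$ modulo large primes $p$, the pairing
\[
H^0\big(M,-(\tfrac{p-1}2-b)K_M\big)\times H^0\big(M,-(\tfrac{p-1}2+b)K_M\big)\to\overline{\mathbb F}_p,\qquad(s,s')\mapsto\tr(ss'),
\]
has zero kernel in the first variable.
\end{maintheorem}

\section{Preliminaries}

\subsection{The moduli space}\label{SS:moduli}
The non-stable locus has codimension at least two in $\cM$, in any characteristic. Indeed, let $E'\subset E$ be a subbundle with quotient $E''$, with ranks $r',r''$ and parabolic slopes $\mu'\ge\mu''$. The bundles admitting a subbundle of this numerical type have codimension at least $-\chi(\mathcal{P}ar\mathcal{H}om(E',E''))$. For our weights, Riemann--Roch gives
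\[
-\chi(\mathcal{P}ar\mathcal{H}om(E',E''))=r'r''(q/2+\mu'-\mu'')\ge(r-1)q/2>1 .
\]
It follows that $M\setminus M^s$ has codimension at least two as well.

The anticanonical bundle of $\cM$ is the theta bundle of level $2r$ attached to our weights, and it descends to an ample line bundle on $M$, see \cite{Pau96,MY20}. As a good quotient of a smooth variety, $M$ is normal with rational singularities. Hence $M$ is a Gorenstein Fano variety with canonical singularities.

A \emph{reduction modulo $p$} is a geometric closed fiber of a model of these data over a finitely generated subring of $\C$. We localize this ring freely. Thus the reductions of $M$ are normal, and they contain the moduli space of stable bundles with a complement of codimension at least two.

From here to the end of Section~\ref{S:pairing} we work over $k=\overline{\mathbb F}_p$, with $p$ large in terms of $r,g,m$.

\subsection{The Frobenius trace}\label{SS:trace}
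On a smooth variety $X$ with local coordinates $z_1,\dots,z_d$, put
\[
\tr\big(u\,(dz_1\wedge\dots\wedge dz_d)^{1-p}\big)=(-1)^d\pt_1^{p-1}\cdots\pt_d^{p-1}u .
\]
This is the $p$-th power of the trace defined by the Cartier operator, so it does not depend on the coordinates \cite[\S1.3]{BK05}. The same formula defines a trace along the fibers of a smooth map, and traces can be computed in stages. If $X$ has only constant functions, then the trace of a global section is the coefficient of $(z_1\cdots z_d)^{p-1}$ at any point. On a projective space, sections of $K^{1-p}$ are homogeneous polynomials, and the trace is the coefficient of the $(p-1)$-th power of the product of the variables. By duality, every $\cO_X^p$-linear map from a vector bundle $\mathcal W$ to $\cO_X^p$ has the form $s\mapsto\tr(ss')$, with $s'\in H^0(X,K_X^{1-p}\otimes\mathcal W^*)$.

Let $G=GL_r$. Denote the matrix units by $e_{ab}$, the strictly upper triangular matrices by $\fn$, and the diagonal ones by $\mathfrak h$. For the complete flag manifold $Fl$, the \emph{Steinberg module} is $St=H^0(Fl,K_{Fl}^{(1-p)/2})$. We use the following facts from \cite{BK05,Jan03}. The module $St$ is irreducible, with lowest weight $\big((p-1)(a-\frac{r+1}2)\big)_{a=1,\dots,r}$. It is free over the restricted enveloping algebra of $\fn$. The pairing $\tr(ss')$ identifies it with its dual. Note that $St\otimes\det^{(p-1)(r-1)/2}$ is a polynomial representation.

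\subsection{Twisted half-canonical sections}
Put $N=2r^2q$. Let $Y$ be a reduced divisor of degree $N$, disjoint from $D$. Let $R=\sum m_c\,c$ be a divisor disjoint from $D+Y$ with $rR\sim Y$, and choose a rational function $\psi_r$ with divisor $Y-rR$. To each point $c\in C$ we attach a representation of $G$:
\[
V_c=St\ \ (c\in D),\qquad V_c=k^r\ \ (c\in Y),\qquad V_c={\det}^{-m_c}\ \ \text{otherwise}.
\]
Let $\Sigma$ be the support of $D$, $Y$ and $R$. On the stack of all vector bundles $E$ of rank $r$, without flags, consider
\[
\omega_E=\det R\Gamma(C,\End E),\qquad \cV_E=\omega_E^{(1-p)/2}\otimes\bigotimes_cV_c(E_c).
\]
Let $\cH_d=\cH_d(R)$ be the space of sections of $\cV$ over the component of degree $d$. By the definition of $St$, these are the sections of the half-canonical power $K^{(1-p)/2}$ of the parabolic stack, twisted by the remaining factors $V_c(E_c)$.

Since $Y\sim rR$, the bundle $\cV$ is trivial along the orbits of the Jacobian $J$ under tensor product. A section in $\cH_d$ is therefore determined by its restriction to the bundles with any one determinant. In particular $\cH_d$ is finite-dimensional.

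The vector bundle $W=\bigotimes_{y\in Y}E_y$ descends to $M^s$, because $r$ divides $N$.

\begin{lemma}\label{L:eigenspaces}
The group $J[r]$ acts on $M^s$ and on $K_M^{(1-p)/2}\otimes W$. Each eigenspace of $H^0(M^s,K_M^{(1-p)/2}\otimes W)$ is the restriction of $\cH_0(R)$, for one of the $r^{2g}$ classes of divisors with $rR\sim Y$.
\end{lemma}

\begin{proof}
Let $U$ be the moduli space of stable parabolic bundles of degree zero. Tensor product gives an \'etale $J[r]$-cover $M^s\times J\to U$, which is the pull-back of $r:J\to J$ by the determinant. The bundle on $U$ corresponding to $\cV$ pulls back to the bundle $K_M^{(1-p)/2}\otimes W$ on the first factor. This defines the action. The eigenspaces are the spaces of sections on $U$ twisted by $\det^*\alpha$, where $\alpha$ is an $r$-torsion line bundle on $J$. By the autoduality of $J$, such a twist changes $R$ by an $r$-torsion class. Sections extend over the non-stable locus, which has codimension at least two.
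\end{proof}

\section{Hecke operators}

\subsection{Definition}
Let $z\in C$ and $1\le j\le r$. The subsheaves $E'\subset E$ with $E/E'\cong k_z^{\,j}$ form a Grassmannian $Gr$. The quotients of $\End E$ and $\End E'$ by their intersection are $T_{Gr}$ and $T_{Gr}^*\otimes K_z^{-1}$ respectively. Hence
\begin{equation}\label{E:hecke}
\omega_{E'}^{-1}=\omega_E^{-1}\otimes K_{Gr}^{-2}\otimes K_z^{j(r-j)} .
\end{equation}
For $z\notin\Sigma$ we can thus define
\[
H_j(z):\cH_d\to\cH_{d+j}\otimes K_z^{(p-1)j(r-j)/2},\qquad (H_j(z)s)(E)=\tr_{Gr}s(E').
\]
These operators depend rationally on $z$. They commute, since modifications at distinct points can be performed in either order.

The map $\bigotimes V_c(E'_c)\to\bigotimes V_c(E_c)$ has poles bounded by $\frac{(p-1)(r-1)}2D+R$ when $j=1$. So $H_1$ is a global section of
\[
\cB=K(D)^{(p-1)(r-1)/2}(R)
\]
with values in operators. For $j=r$ we have $E'=E(-z)$, and $H_r(z)$ is a section of $\cO(rR-Y)$. Thus $H_r(z)$ is $\psi_r(z)$ times a fixed isomorphism $\cH_d\to\cH_{d+r}$. We identify these two spaces by this isomorphism. Then all Hecke operators act on the finite-dimensional space
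\[
\cH=\cH_0\oplus\dots\oplus\cH_{r-1},
\]
and $H_r(z)=\psi_r(z)$. A common eigenvector $s\in\cH$ has \emph{eigenvalues} $\psi_1,\dots,\psi_r$, defined by $H_j(z)s=\psi_j(z)s$. Here $\psi_1\in H^0(C,\cB)$, and $\psi_j$ is a rational section of $K^{(p-1)j(r-j)/2}$.

\subsection{Local description}
Let $t$ be a coordinate at a point $c$. Consider the stack of bundles trivialized on the formal disc at $c$, and let $\mathbb M$ be the space of sections of $\cV$ on it, with the factor $V_c$ omitted. The determinant central extension of $G((t))$ acts on $\mathbb M$, see \cite{Fal03,FBZ04}. The extension splits over $G[[t]]$ and over $\ker(G[t^{-1}]\to G)$. We have
\[
\cH\subset(\mathbb M\otimes V_c)^{G[[t]]}.
\]
The line bundle $\omega^{-1}$ has level $2r$. So the level of $\mathbb M$ is $r(p-1)\equiv-r$, which is the critical level.

For $X\in\mathfrak{gl}_r$ and a formal parameter $z$, let $X(z)=X/(t-z)=\sum_{i\ge0}z^iXt^{-i-1}$. On $\mathbb M\otimes V_c$ this element acts by
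\[
\hat X(z)=X(z)\otimes1-z^{-1}\,1\otimes X .
\]
Let $\varpi_j=(1,\dots,1,0,\dots,0)$ with $j$ entries equal to $1$, let $\varpi_0=0$, and put $\tau_j(z)=(1-z/t)^{\varpi_j}$. The big cell of $Gr$ consists of the lattices
\[
\Big(1+\sum_{a\le j<b}u_{ab}e_{ab}\Big)\,t^{\varpi_j}\tau_j(z)\,k[[t]]^r .
\]
The trace is the coefficient of $\prod u_{ab}^{p-1}$. We write $\doteq$ for equality up to a non-zero constant that depends only on $r$, $p$ and discrete indices. Trivializing $K$ by $dt$, we obtain
\begin{equation}\label{E:local}
H_j(z)s\doteq t^{\varpi_j}\tau_j(z)\prod_{a\le j<b}\hat e_{ab}(z)^{p-1}\,s ,
\end{equation}
where $t^{\varpi_j}\tau_j(z)$ acts on $V_c$ through its value at $t=0$.

To justify the normalization, note that the lift of $t^{\varpi_j}\tau_j(z)$ given by \eqref{E:hecke} differs from a fixed lift of $t^{\varpi_j}$, times the split lift of $\tau_j(z)$, by a universal unit of $k[[z]]$. This unit is homogeneous under the simultaneous rescaling of $t$ and $z$. Hence it is constant. For the same reason the lifts of $\tau_j(z)$ and $t^{\varpi_i}$ commute.

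The next lemma is the place where a marked point is needed.

\begin{lemma}\label{L:nonzero}
No eigenvalue $\psi_j$ vanishes identically.
\end{lemma}

\begin{proof}
Take $c\in D$ in \eqref{E:local}, and let $s\neq0$. Up to sign, the coefficient of the lowest power of $z$ in $\prod\hat e_{ab}(z)^{p-1}s$ is $(1\otimes\prod e_{ab}^{p-1})s$. The invariant tensor $s$ defines a non-zero $G$-map $St^*\to\mathbb M$, which is injective by irreducibility. Moreover $\prod e_{ab}^{p-1}$ is non-zero on $St$, by freeness. So this coefficient does not vanish.
\end{proof}

\section{Equations for the eigenvalues}

Fix a common eigenvector $s$. Put $\psi_0=1$ and
\[
\eta_j=\frac{\psi_{j-1}\psi_{j+1}}{\psi_j^2}\qquad(1\le j<r).
\]
These are rational sections of $K^{1-p}$. In a coordinate, consider the operator
\begin{equation}\label{E:miura}
L=\Big(\pt-\pt\log\frac{\psi_r}{\psi_{r-1}}\Big)\cdots\Big(\pt-\pt\log\frac{\psi_1}{\psi_0}\Big)
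=\frac{\psi_r}{\psi_{r-1}}\,\pt\,\eta_{r-1}^{-1}\,\pt\cdots\eta_1^{-1}\,\pt\,\psi_1^{-1}.
\end{equation}
A change of coordinate multiplies $\eta_j\,dt$ by a $p$-th power. So $Ly=0$ is a well-defined equation for local sections $y$ of $\cB$.

\begin{proposition}\label{P:equations}
The following holds.
\begin{itemize}
\item[(i)] For each $j$, the function $\tr(\eta_j)$ is a non-zero constant.
\item[(ii)] The equation $Ly=0$ is regular outside $D+Y$. At the points of $D$ it has regular singularities, with all exponents zero. At the points of $Y$ it has regular singularities with exponents $0,1,\dots,r-2,r$ and without logarithms.
\end{itemize}
\end{proposition}

The last condition means that the recursion for a power series solution is unobstructed at the exponent $r$. The proof occupies this section.

\subsection{A Satake formula}
Let $c\notin\Sigma$ be a point at which no $\psi_j$ vanishes. For a dominant $\lambda\in\mathbb Z^r$, put
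\[
\fn_\lambda=\mathrm{span}\{e_{ab}t^{-i}: a<b,\ 1\le i\le\lambda_a-\lambda_b\},\qquad
\sigma_\lambda=\prod(e_{ab}t^{-i})^{p-1},\qquad \Phi_\lambda=t^\lambda\sigma_\lambda .
\]
The product runs over the displayed basis. Grade the restricted enveloping algebra of $\fn_\lambda$ by giving $e_{ab}$ the degree $b-a$. Then $\sigma_\lambda$ spans the part of top degree. Hence it does not depend on the order of the factors, it is unchanged by a unimodular change of basis within each root space, and $\sigma_\lambda\fn_\lambda=0$.

Let $U$ be the enveloping algebra of $t^{-1}\mathfrak{gl}_r[t^{-1}]$, in which $Xt^{-i}$ has degree $i$. Let $U_0\subset U$ be the enveloping algebra of $t^{-1}\mathfrak h[t^{-1}]$. If $P\in U$ has weight zero for the diagonal torus, let $\pi(P)\in U_0$ be its projection along $t^{-1}\fn[t^{-1}]\cdot U$. Define a character $\chi$ of $U_0$ by
\[
\chi\big(e_{11}(z)+\dots+e_{jj}(z)\big)=-\psi_j'(z)/\psi_j(z).
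\]
In degrees below $p$ the loop $\tau_j(z)$ acts as an element of $U_0[[z]]$, and $\chi(\tau_j(z))\equiv\psi_j(z)/\psi_j(0)$ modulo $z^p$.

\begin{lemma}\label{L:satake}
Let $\lambda=\sum_{j=1}^rn_j\varpi_j$ with all $n_j\ge p$. Then $\Phi_\lambda s\doteq\prod\psi_j(0)^{n_j}s$. If $P\in U$ has weight zero and degree less than $p$, then
\[
\Phi_\lambda Ps=\chi(\pi(P))\,\Phi_\lambda s .
\]
\end{lemma}

\begin{proof}
We claim that, for $\lambda=\varpi_{j_1}+\dots+\varpi_{j_l}$,
\begin{equation}\label{E:product}
H_{j_1}(z_1)\cdots H_{j_l}(z_l)s\doteq\Phi_\lambda\,\tau_{j_1}(z_1)\cdots\tau_{j_l}(z_l)\,s .
\end{equation}
For $l=1$ this is \eqref{E:local}, because $\tau_j(z)$ conjugates $e_{ab}(z)$ into $e_{ab}t^{-1}$ when $a\le j<b$. For the induction step write $\tau$ for the product of the first $l$ loops and $\varpi=\varpi_{j_{l+1}}$. Then
\[
\Phi_\lambda\tau\,\Phi_\varpi\doteq t^{\lambda+\varpi}\,(t^{-\varpi}\sigma_\lambda t^\varpi)\,(\tau\sigma_\varpi\tau^{-1})\,\tau .
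\]
The quotient of the $a$-th and $b$-th entries of $\tau$ is a polynomial in $t^{-1}$, with constant term $1$ and degree at most $\lambda_a-\lambda_b$. So the factors in the two parentheses together form a unimodular basis of $\fn_{\lambda+\varpi}$. This proves \eqref{E:product}.

The left side of \eqref{E:product} equals $\prod\psi_{j_i}(z_i)\,s$. The coefficients of $\prod\tau_{j_i}(z_i)$ span the part of $U_0$ of degree less than $p$, since every index occurs at least $p$ times. This gives the assertion for $P\in U_0$. In general $P-\pi(P)\in\fn_\lambda U$, and this is annihilated by $\sigma_\lambda$.
\end{proof}

\subsection{The Cartier equations}
We prove (i) by computing the trace on $Gr$ in a second chart. Put $e_+=e_{j,j+1}$ and $e_-=e_{j+1,j}$. Let $\mu=\varpi_{j-1}+\varpi_{j+1}-\varpi_j$, which arises from $\varpi_j$ by exchanging the entries $j$ and $j+1$. Both $s$ and $H_j(0)s$ are invariant under permutation matrices, so
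\[
H_j(0)s\doteq t^\mu\prod_{\mu_a-\mu_b=1}(e_{ab}t^{-1})^{p-1}s .
\]
The factors commute, and only $e_-t^{-1}$ is lower triangular.

Take $\lambda$ with all $n_i>p$. The upper triangular factors, together with $t^{-\mu}\fn_\lambda t^\mu$, span the nilpotent Lie algebra $\fn_{\lambda+\mu}\oplus k\,e_+$. As above, the order of the factors in its top element is irrelevant. Since $e_+s=0$, we get
\begin{equation}\label{E:chart}
\Phi_\lambda H_j(0)s\doteq\Phi_{\lambda+\mu}\,e_+^{p-1}(e_-t^{-1})^{p-1}s=\Phi_{\lambda+\mu}Ps,
\qquad P=(\mathrm{ad}\,e_+)^{p-1}\big((e_-t^{-1})^{p-1}\big).
\end{equation}
The element $P$ is the coefficient of $(u\epsilon)^{p-1}$ in the action of
\[
(1+ue_+)(1+\epsilon e_-/t)(1-ue_+)=1+\frac\epsilon t\begin{pmatrix}u&-u^2\\1&-u\end{pmatrix}.
\]
Write this matrix as a product of an upper unipotent, a diagonal and a lower unipotent matrix. The diagonal factor has the entries $(1-z/t)^{-1}$ and $1-z/t$, where $z=u\epsilon$. It equals $\tau_{j-1}(z)\tau_{j+1}(z)\tau_j(z)^{-2}$, with $\tau_0=1$. Therefore $\chi(\pi(P))$ is the coefficient of $z^{p-1}$ in $\eta_j(z)/\eta_j(0)$, that is,
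\[
\chi(\pi(P))=\tr(\eta_j)(c)/\eta_j(0).
\]
By Lemma~\ref{L:satake}, equation \eqref{E:chart} now reads
\[
\psi_j(0)\doteq\frac{\psi_{j-1}(0)\psi_{j+1}(0)}{\psi_j(0)}\cdot\frac{\tr(\eta_j)(c)}{\eta_j(0)} .
\]
Thus $\tr(\eta_j)(c)\doteq1$. The constant does not depend on $c$, and (i) follows.

\subsection{The oper equation}
At an arbitrary point $c$, consider the column determinant
\[
\hat L_c=\sum_{w\in S_r}\mathrm{sgn}(w)\,\big(\delta_{w(r)r}\pt_z+\hat e_{w(r)r}(z)\big)\cdots\big(\delta_{w(1)1}\pt_z+\hat e_{w(1)1}(z)\big).
\]
By \cite{CM09}, the coefficients of this determinant are Segal--Sugawara vectors. In other words, on $(\mathbb M\otimes V_c)^{G[[t]]}$ the Laurent coefficients of $\hat L_c$ act as central elements at the critical level. (The reversed order of the columns is obtained by conjugating with a permutation matrix.) Centrality and invariance under $G[[t]]$ are identities with integer coefficients, so they hold modulo $p$.

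Consequently these coefficients act on $\cH$ and commute with each other. They also commute with the operators at all other points, and with the Hecke operators, which are spanned by modifications away from $c$. Without changing the $\psi_j$, we may assume that $s$ is an eigenvector for all of them. Then $\hat L_c$ acts on $s$ by a scalar operator $L_c\in k((z))[\pt_z]$.

Let $t$ be a rational function which is \'etale at $c$, and use $t-t(c')$ as coordinate at nearby points $c'$. The operators $L_{c'}|_{z=0}$ are then the values of a rational operator whose expansion at $c$ is $L_c$. This is the usual Ward identity \cite{FBZ04}. Indeed, on the completion of $C$ along the moving divisor $c+c'$, the element $X/(t-t(c'))$ acts as a modification at $c'$ and as a gauge transformation at $c$. The latter is cancelled by its action on $V_c$.

At a general point, the projection $\pi$ of the determinant is $(\pt+e_{rr}(z))\cdots(\pt+e_{11}(z))$. So Lemma~\ref{L:satake} identifies the rational operator with \eqref{E:miura}. Hence $L_c$ is the expansion of $L$ at every point $c$.

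The coefficient of $\pt^{r-i}$ in $\hat L_c$ has a pole of order at most $i$. The most singular terms form the determinant built from $\pt-e_{ab}/z$ acting on $V_c$. It acts by scalars, which can be computed on $V_c/\fn V_c$. If $\nu$ is the lowest weight of $V_c$, the result is $(\pt-\nu_r/z)\cdots(\pt-\nu_1/z)$, with exponents $\nu_a+a-1$. There are three cases.

For $V_c=\det^{-m_c}$, the operator becomes regular when it is written in a local frame of $\cB$. For $V_c=St$, all exponents are congruent to $-(p-1)(r-1)/2$, so they are zero in a local frame of $\cB$. For $V_c=k^r$, the exponents are $0,\dots,r-2,r$, and the components of $s$ generate a quotient of a Weyl module. In characteristic zero, the center acts on a Weyl module through opers without monodromy \cite{FG10}. Here this amounts to $r-1$ polynomial identities with rational coefficients, which depend only on $r$. They persist modulo large $p$. This completes the proof of Proposition~\ref{P:equations}.

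\section{Eigenvalues for a general twist}

\begin{proposition}\label{P:general}
Fix the class of $R$, and let $Y\in|rR|$ be general. Then, for every common eigenvector in $\cH$, all zeros of $\psi_1\in H^0(C,\cB)$ have order at most $r$.
\end{proposition}

\begin{proof}
We attach a flat bundle to the eigenvalues, and then count parameters.

\emph{Step 1: the flat bundle.}
At the generic point of $C$, put $\cP=\bigoplus_{a=1}^rK^{p(a-1)}$. Each summand has its canonical connection $\nabla^{can}$, and $\eta_a$ is a map $K^{pa}\to K^{p(a-1)}\otimes K$. Set $\nabla=\nabla^{can}-\sum\eta_a$. Let $\beta:\cP\to\cB$ be the projection to the first summand, followed by multiplication with $\psi_1$. By \eqref{E:miura}, $\beta$ and its derivatives identify $\cP$ with the bundle of $(r-1)$-jets of $\cB$, and $\nabla$ with the equation $Ly=0$. The determinant of this identification, the Wronskian of $\beta$, is $\psi_r$.

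We extend $\cP$ to $C$ by Proposition~\ref{P:equations}(ii). Outside $Y$ we use the bundle of jets, with logarithmic derivatives at $D$. At a point of $Y$ we use the jets of truncated power series solutions of orders $0,\dots,r-2,r$. Then $\nabla$ has logarithmic poles with nilpotent residues along $D$, and no other poles. The bundle $\cP$ is a subsheaf of the logarithmic jet bundle, and the Wronskian of $\beta$ has divisor $Y$. In particular $Y$ is determined by $(\cP,\nabla,\beta)$, and $\det\cP=K(D)^{p\binom r2}$.

The partial sums of the summands extend to a horizontal flag of subbundles. Its graded pieces carry canonical connections with zero residues. So they have the form
\[
\xi_a^p,\qquad\xi_a=K(D)^{a-1}(B_a),\qquad B_1+\dots+B_r=0,
\]
for divisors $B_a$. The $p$-curvature is nilpotent, and the map it induces from $\xi_{a+1}^p$ to $\xi_a^p\otimes K(D)^p$ is $\pm\tr(\eta_a)$ times the tautological rational map. By Proposition~\ref{P:equations}(i) this factor is a non-zero constant. Since the $p$-curvature is regular,
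\[
B_1\ge B_2\ge\dots\ge B_r .
\]
If $B_1=0$, then the horizontal section corresponding to $\psi_1$ vanishes nowhere, and so $\psi_1$ has zeros of order at most $r$. We must show that $B_1\ne0$ does not occur for general $Y$. Note that $p\deg B_1\le\deg\cB$, so the degrees of the $B_a$ are bounded.

\emph{Step 2: the choices of $\beta$.}
We have
\[
\mu(\cP)=\tfrac12p(r-1)q,\qquad\deg\cB=\mu(\cP)+N/r-\tfrac12(r-1)q .
\]
The inclusion into the jet bundle bounds $\mu_{\max}(\cP)-\mu(\cP)$ independently of $p$. The degree of a horizontal subbundle is divisible by $p$, because the residues are nilpotent. For large $p$, it follows that no proper term of the Harder--Narasimhan filtration is horizontal. Hence consecutive slopes differ by at most $q$, and $\mu_{\max}(\cP)\le\mu(\cP)+(r-1)q$. By our choice of $N$ we get $H^1(\cP^*\otimes\cB)=0$. Riemann--Roch gives
\begin{equation}\label{E:betas}
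\dim\PP\Hom(\cP,\cB)=N-\tbinom r2q-r(g-1)-1=N-g-n .
\end{equation}

\emph{Step 3: the choices of $\cP$.}
For large $p$, the logarithmic inverse Cartier transform is an exact equivalence from nilpotent logarithmic Higgs bundles to logarithmic flat bundles with nilpotent $p$-curvature and nilpotent residues \cite{OV07,Sch08,Lan16}. It is algebraic in families. So $\cP$ comes from a Higgs bundle $(\cQ,\theta)$ with a flag whose graded pieces are the $\xi_a$. After rescaling, $\theta$ induces the tautological maps $\xi_{a+1}\to\xi_a\otimes K(D)$.

Fix the divisors $B_a$. The deformations of these data are controlled by the complex
\[
\mathrm{ad}\,\theta:\ \fn_\cQ\longrightarrow[\fn_\cQ,\fn_\cQ]\otimes K(D),
\]
where $\fn_\cQ$ is the bundle of endomorphisms that strictly lower the flag. This map is generically surjective, since $\theta$ is generically regular nilpotent. So $\mathbb H^2=0$, and the data form a smooth stack of dimension
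\[
\chi\big([\fn_\cQ,\fn_\cQ]\otimes K(D)\big)-\chi(\fn_\cQ)=\tbinom r2q+(r-1)(g-1)-\deg(B_1-B_r)=n-\deg(B_1-B_r).
\]
At each point in the support of the $B_a$, the divisor $B_1-B_r$ has multiplicity at least two, because $\sum B_a=0$. So varying the $B_a$ contributes at most $\frac12\deg(B_1-B_r)$ parameters.

A unipotent automorphism that fixes $[\beta]$ is the identity, since the Wronskian is non-zero. Together with \eqref{E:betas}, this shows that the divisors $Y$ which arise with $B_1\ne0$ form a set of dimension at most $N-g-1$. But $\dim|rR|=N-g$.
\end{proof}

\section{Non-degeneracy of the trace pairing}\label{S:pairing}

\begin{proposition}\label{P:nondeg}
Let $Y$ be a general member of a complete linear system of degree $N$. For every non-zero $s\in H^0(M^s,K_M^{(1-p)/2}\otimes W)$ there is a section $s'\in H^0(M^s,K_M^{(1-p)/2}\otimes W^*)$ with $\tr(ss')\ne0$.
\end{proposition}

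\begin{proof}
The kernel of the pairing is stable under $J[r]$. By Lemma~\ref{L:eigenspaces} we may therefore assume that $s\in\cH_0(R)$. Proposition~\ref{P:general} applies to all $r^{2g}$ classes $R$ at once.

\emph{Step 1: iterated Hecke operators.}
Let $\Lambda$ be a line bundle of large degree $l$. The expression $H_1(z_1)\cdots H_1(z_l)s$ is symmetric in the $z_i$. Restricted to $|\Lambda|\subset\mathrm{Sym}^lC$, it is a homogeneous polynomial $\Psi$ on $H^0(\Lambda)$ of degree $\deg\cB$, with values in $\cH_l$.

Choose a complete flag in $\cH$ which is invariant under the Hecke operators. On the first graded piece in which $s$ is non-zero, $\Psi$ is equal to $s$ times the scalar polynomial $\prod\psi_1(z_i)$, for some eigenvalue $\psi_1$. This polynomial is the product of the evaluation functionals at the zeros of $\psi_1$, taken with their multiplicities. For large $l$ the functionals at distinct zeros are linearly independent. The multiplicities are less than $p$, by Proposition~\ref{P:general}. So in suitable linear coordinates $\Psi$ contains a monomial with all exponents less than $p$.

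The coefficient of this monomial is a non-zero element of $\cH_l$. It does not vanish at a general bundle $E_0$ with determinant $\Lambda$. Hence there are a covector $\gamma\in\cV_{E_0}^*$ and a monomial $\varphi$, of degree $(p-1)h^0(\Lambda)-\deg\cB$, such that
\begin{equation}\label{E:nonzero}
\tr_{|\Lambda|}\big(\varphi\cdot\langle\gamma,\Psi(E_0)\rangle\big)\neq0 .
\end{equation}

\emph{Step 2: the space of subsheaves.}
Let $Z$ be the variety of subsheaves $E\subset E_0$ of rank $r$ with trivial determinant, together with flags on $E$ that make it a stable parabolic bundle. There are maps
\[
\phi:Z\to M^s,\qquad\delta:Z\to|\Lambda| ,
\]
where $\delta$ is the divisor of the determinant of the inclusion.

The bundles $E$ form a bounded family, and $E_0$ is general of large degree. So $\mathrm{Ext}^1(E,E_0)=0$, and evaluation of $\Hom(E,E_0)$ at any two points is surjective. Thus, \'etale locally over $M^s$, the variety $Z$ is an open subset of a $\PP^{h-1}$-bundle, where $h=rl-r^2(g-1)$. Its complement, consisting of the non-injective maps, has codimension at least two. Hence $Z$ is smooth and $\phi_*\cO_Z=\cO_{M^s}$.

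Let $Q$ be the image of $Z$ under forgetting the flags. Over the reduced divisors in $|\Lambda|$, the fibers of $Q$ are open subsets of $(\PP^{r-1})^l$. There \eqref{E:hecke} gives an isomorphism
\begin{equation}\label{E:quot}
\omega_E^{-1}\cong\omega_{E_0}^{-1}\otimes K_Q^{-2}\otimes\delta^*\big(K_{|\Lambda|}^2\otimes\cO((r-1)(2g-2))\big).
\end{equation}
We claim that it extends to all of $Q$. The discriminant in $|\Lambda|$ is irreducible. The fibers of the Quot scheme of $E_0$ over $\mathrm{Sym}^lC$ are irreducible of dimension $l(r-1)$. So the preimage of the discriminant is a single prime divisor, and it has positive degree on the fibers of $\phi$. On such a fiber the left side of \eqref{E:quot} is trivial. The right side has degree
\[
2h+r\big(-2(l-g+1)+(r-1)(2g-2)\big)=0 .
\]
Hence \eqref{E:quot} has neither a zero nor a pole along this divisor.

\emph{Step 3: the dual section.}
The inclusion $E\subset E_0$ maps $\bigotimes V_c(E_c)$ to $\bigotimes V_c(E_{0,c})$, twisted by the pull-back of the line bundle that $\frac{(p-1)(r-1)}2D+R$ defines on $|\Lambda|$. We compose this map with $\gamma$ and multiply by $\varphi$. We use \eqref{E:quot}, the equality $\phi^*K_M=\omega_E\otimes K_{Z/Q}$, and the identification of $St^*$ with $H^0(Fl,K_{Fl}^{(1-p)/2})$. The result is a homomorphism
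\[
\phi^*\big(K_M^{(1-p)/2}\otimes W\big)\longrightarrow K_Z^{1-p}.
\]
Follow it by $\tr_Z$ and push forward by $\phi$. Since $\phi_*\cO_Z=\cO_{M^s}$, we obtain an $\cO^p$-linear map from $K_M^{(1-p)/2}\otimes W$ to $\cO_{M^s}^p$. By duality it is $\tr(\,\cdot\,s')$ for some section $s'$.

We evaluate this map on $s$ at the generic point of $Z$, taking the trace in stages. The trace along the flag manifolds gives the pairing on the Steinberg modules. The trace along $(\PP^{r-1})^l$ gives the $l$ Hecke operators. What remains is the left side of \eqref{E:nonzero}. So $\tr(ss')\neq0$.
\end{proof}

\begin{proof}[Proof of Main Theorem~\ref{T:pairing}]
The bundles $W$, for all $Y$, form one vector bundle on the model of $M^s\times C^N$. So there is an integer $b$, independent of $p$ and $Y$, such that $K_M^{-b}\otimes W$ has a non-zero section $w$ on $M^s$. Let $s$ be a non-zero section of $-(\frac{p-1}2-b)K_M$. Proposition~\ref{P:nondeg}, applied to $sw$, gives a section $s'$ with $\tr(s\,\langle w,s'\rangle)\ne0$. The section $\langle w,s'\rangle$ of $-(\frac{p-1}2+b)K_M$ extends to $M$ by normality.
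\end{proof}

\section{Application to K\"ahler--Einstein metrics}

We return to the complex numbers. Let $F$ be a prime divisor on a resolution $\tilde M$ of $M$. Put $\cR_a=H^0(M,-aK_M)$, and let $\cF^i\cR_a$ be the subspace of sections with $\ord_F\ge i$.

\subsection{The volume inequality}

\begin{proof}[Proof of Main Theorem~\ref{T:vol}]
Include $\tilde M$ and $F$ in the model, and reduce modulo a large prime $p$. Put $a=\frac{p-1}2-b$ and $a'=\frac{p-1}2+b$. Let $s\in\cR_a$ and $s'\in\cR_{a'}$ be sections on the reduction. As a rational section of $K_{\tilde M}^{1-p}$, the product $ss'$ has order
\[
\ord_F(ss')-(p-1)(A-1)
\]
along $F$. If $\ord_F(ss')>(p-1)A$, this order is at least $p$. Then the constant $\tr(ss')$ vanishes along $F$, so it is zero.

By Main Theorem~\ref{T:pairing}, for $i+i'>(p-1)A$ the space $\cF^i\cR_a$ therefore injects into the dual of $\cR_{a'}/\cF^{i'}\cR_{a'}$. Thus
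\[
\dim\cF^i\cR_a+\dim\cF^{i'}\cR_{a'}\le\dim\cR_{a'} .
\]
By semicontinuity the left side can only be smaller over $\C$. By Serre vanishing the right side is the same over $\C$. So the inequality holds for the complex variety $M$, for all large primes $p$. Divide by $(p/2)^n/n!$, let $p\to\infty$, and use the continuity of the volume.
\end{proof}

Integration over $[0,2A]$ gives \eqref{E:beta}. Hence $M$ is K-semistable.

\subsection{Invariant divisors}
Now let $q\ge2$. The group $\Gamma=\Hom(\pi_1(C\setminus D),\mu_r)$ acts on $M$ by tensor product. It also acts on $\cM$, by tensoring with parabolic line bundles. It has no fixed point in $M$. Indeed, the endomorphism representation of a fixed point would contain all $r^{q+1}$ characters in $\Gamma$, whereas its dimension is $r^2$.

We will show that for a $\Gamma$-invariant $F$ the two terms in Main Theorem~\ref{T:vol} have different behavior near $\tau=0$.

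\begin{lemma}\label{L:bottom}
If the center of $F$ on $M$ is not a point, then there is $c_0>0$ such that $v(0)-v(\epsilon)\ge c_0\epsilon^{n-1}$ for small $\epsilon>0$.
\end{lemma}

\begin{proof}
Choose sections $s_0,s_1$ of one multiple of $-K_M$, with $\ord_F=0$, whose ratio is non-constant on the center. The graded ring of $\bigoplus\cR_a$ associated with $\ord_F$ is a domain of transcendence degree $n+1$. So, after taking powers, we can add sections $s_2,\dots,s_n$ of the same degree such that the $n+1$ initial forms are algebraically independent. The monomials of degree $a$ in $s_0,\dots,s_n$ with $\ord_F<\epsilon a$ are then linearly independent modulo $\cF^{\epsilon a}$. For large $a$, their number is at least a fixed multiple of $\epsilon^{n-1}a^n$.
\end{proof}

At a marked point $x$, a parabolic bundle is a periodic chain of bundles with $E_{i+r}=E_i(-x)$. Omitting the terms in one residue class modulo $r$ defines a smooth $\PP^1$-fibration $\pi_{x,i}:\cM\to\cM_{x,i}$. The anticanonical bundle has degree $2$ on its fibers.

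We use two consequences of the uniformization of $\cM$ by affine flag varieties \cite{LS97}. First, any two points of $\cM$ are joined by a chain of such fibers. Second, a line bundle on $\cM$ is determined by its degrees on these fibers, and the sum of the $r$ degrees at a marked point is the same for all marked points. This sum is the \emph{level}.

\begin{lemma}\label{L:divisor}
There are a prime divisor $\Delta$ on $\cM$ and $c_1>0$ such that
\[
2a-\ord_\Delta s\le c_1\,(2aA-\ord_Fs)\qquad\text{for all }a\text{ and all }0\neq s\in\cR_a .
\]
\end{lemma}

\begin{proof}
By a chart we mean a smooth morphism $P\to\cM$ from an irreducible variety. Let $w$ be a divisorial valuation with center on a chart $P$. Let $Z(w)\subset\cM$ be the closure of the image of its center, and put
\[
\df_w(s)=2aA_P(w)-w(s).
\]

\emph{The initial valuation.} By semistable reduction, there is a generically finite cover of $\tilde M$ which maps to the semistable locus of $\cM$ near the generic point of a divisor above $F$. Take the fiber product with a chart. It is smooth over this cover and generically finite over the chart. We obtain a valuation $w$ on the chart with $Z(w)\ne\cM$, and a constant $c>0$ with $w(s)=c\ord_Fs$ for all $s$. The order of a pluricanonical section in a logarithmic frame is preserved by smooth pull-back, and is multiplied by the ramification index under finite maps. Hence $A_P(w)=cA$, and $\df_w(s)=c\,(2aA-\ord_Fs)$.

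\emph{Two ways of changing $w$.} Let $P\to T$ be smooth, and suppose that $w$ restricts on $T$ to $b'\ord_S$ with $b'>0$. Make a base change to a smooth model of $T$ carrying the divisor $S$. Let $P'$ be the new total space and $S'$ the preimage of $S$. Then $A_P(w)-b'A_T(S)$ is the log discrepancy of $w$ for the pair $(P',S')$. In particular it is non-negative.

It follows that restriction along a smooth morphism of charts does not increase the defect. Pull-back along such a morphism preserves the defect. Using fiber products, we can therefore move $w$ to any chart whose image meets $Z(w)$, without changing $Z(w)$ and without increasing the defect. After this move, the center of $w$ is a component of the preimage of $Z(w)$.

Next suppose that $Z(w)$ has codimension at least two. Choose as chart the $\PP^1$-bundle $P\to T$ obtained from $\pi_{x,i}$ over a chart $T$ of $\cM_{x,i}$. The restriction of $w$ to $T$ is non-trivial, so we are in the situation above. Write the divisor of $s$ on $P'$ as $\nu S'+S''$, where $S''$ does not contain $S'$. Then $S''$ has degree $2a$ on the general fiber in $S'$. By inversion of adjunction, $(P',S'+\frac1{2a}S'')$ is log canonical over the generic point of $S$. So
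\[
A_P(w)-b'A_T(S)\ge\frac{w(s)-b'\nu}{2a}.
\]
This says that $w'=b'\ord_{S'}$ satisfies $\df_{w'}\le\df_w$. Moreover $Z(w')$ is the closure of the union of the fibers of $\pi_{x,i}$ that meet $Z(w)$.

\emph{Conclusion.} A proper closed subset of $\cM$ cannot be a union of fibers for all $\pi_{x,i}$. So we can increase the dimension of $Z(w)$ by one at a time, until it is a prime divisor $\Delta$. After one more change of chart, $w$ is a positive multiple of $\ord_\Delta$.
\end{proof}

\begin{lemma}\label{L:level}
The level of a $\Gamma$-invariant divisor $\Delta$ on $\cM$ is divisible by $r$.
\end{lemma}

\begin{proof}
If $m\ge2$, some element of $\Gamma$ permutes the $r$ fibrations at $x_1$ cyclically. So the $r$ degrees of $\Delta$ at $x_1$ are equal.

If $m=1$, then $g\ge2$ and $\Gamma=J[r]$. The divisor $\Delta\times J$ descends to the stack of parabolic bundles of degree zero. Pull its line bundle back to $J^r$ by $(L_1,\dots,L_r)\mapsto\bigoplus L_a$, with the standard flag. Let $\kappa$ be the resulting N\'eron--Severi class on the first factor. On the tuples with trivial product the class is $\ell\sum_a\Theta_a$, where $\ell$ is the level and $\Theta$ is the principal polarization. Now
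\[
(L^r,\cO,\dots,\cO)=L\otimes(L^{r-1},L^{-1},\dots,L^{-1}),
\]
and so $r^2\kappa=\ell\,r(r-1)\Theta$. Since $\Theta$ is primitive, $r$ divides $\ell$.
\end{proof}

\begin{proposition}\label{P:top}
If $F$ is $\Gamma$-invariant, then $v(2A-\epsilon)=O(\epsilon^n)$ as $\epsilon\to0$.
\end{proposition}

\begin{proof}
We may assume that $v(2A-\epsilon)>0$ for all $\epsilon>0$. Let $\Delta'$ be the union of the $\Gamma$-translates of the divisor $\Delta$ from Lemma~\ref{L:divisor}. The filtration $\cF$ is $\Gamma$-invariant. So every section in $\cF^{a(2A-\epsilon)}\cR_a$ vanishes along all of $\Delta'$ to order at least $a(2-c_1\epsilon)$.

Restrict such sections to a general fiber of $\pi_{x,i}$, and let $\epsilon\to0$. It follows that $\Delta'$ has degree $0$ or $1$ on these fibers, for all $x$ and $i$. Not all degrees are zero, because $\Delta'$ defines a non-zero effective divisor on the projective variety $M$. By Lemma~\ref{L:level}, all degrees are then equal to $1$. Hence $2\Delta'\sim-K_M$, and
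\[
v(2A-\epsilon)\le\vol\big(-K_M-(2-c_1\epsilon)\Delta'\big)=(c_1\epsilon/2)^n\,v(0).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Main Theorem~\ref{T:KE}]
K-semistability was shown above. Let $q\ge2$, and let $F$ be a $\Gamma$-invariant prime divisor over $M$. Its center is not a point, since $\Gamma$ has no fixed points. By Lemma~\ref{L:bottom} and Proposition~\ref{P:top},
\[
v(\epsilon)+v(2A-\epsilon)\le v(0)-c_0\epsilon^{n-1}+O(\epsilon^n)<v(0)
\]
for all small $\epsilon>0$. Together with Main Theorem~\ref{T:vol}, this shows that \eqref{E:beta} is strict for $F$.

By Zhuang's equivariant criterion \cite{Zhu21}, a Fano variety with an action of a reductive group is K-polystable if \eqref{E:beta} is strict for all invariant prime divisors over it. So $M$ is K-polystable. The K\"ahler--Einstein metric exists by \cite{CDS15,Tia15} in the smooth case, and by \cite{LXZ22} in general.
\end{proof}

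\end{document}
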